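# Non-tempered branching laws for real unitary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the discrete spectrum of the restriction to $U(p-1,q)$ of every weakly fair module $A_{\mathfrak q}(\lambda)$ of $U(p,q)$, that is, of every member of every Arthur packet of good parity. We also determine $\operatorname{Hom}_{U(p-1,q)}(\Pi^\infty,\pi^\infty)$ for all cohomological unitary representations $\Pi$ and $\pi$. One alternating-sign rule gives both answers. It proves the "period implies relevance" conjecture of Gan, Gross and Prasad for cohomological representations, and it solves the relative branching problem of Ørsted and Speh in every rank. The main new tool is that the big theta lift commutes with all but two elementary translation functors.

## 1. Results

### 1.1. Parameters

Let $V$ be a Hermitian space of signature $(p,q)$, and put $\operatorname{sgn}V=p-q$. We use the double cover $G_V=\{(g,z)\in U(V)\times U(1):z^2=\det g\}$, with maximal compact subgroup $K_V$. Its characters $\det^t$ are defined for $t\in\frac12\mathbb Z$.

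A *block* is a triple $B=(t;p,q)$ with $t\in\frac12\mathbb Z$ and integers $p,q\ge0$. It has *centre* $t$, *length* $|B|=p+q$, and $\operatorname{sgn}B=p-q$. Its *entries* are the $|B|$ numbers
$$t+\tfrac{|B|-1}2,\quad t+\tfrac{|B|-3}2,\quad\dots,\quad t-\tfrac{|B|-1}2 .$$
We call $B$ *empty* if $|B|=0$, a *singleton* if $|B|=1$, and *definite* if $pq=0$. Put $\bar B=(t;q,p)$. A bar over a sequence of blocks applies to each block.

A *parameter* for $V$ of *class* $c\in\frac12\mathbb Z/\mathbb Z$ is a sequence $\mathbf B=(B_1,\dots,B_k)$ of blocks whose signatures add up to that of $V$, with
$$t_1\ge\dots\ge t_k,\qquad t_i+\tfrac{|B_i|-1}2\equiv c \pmod{\mathbb Z}.$$
Let $A(\mathbf B)$ be the module cohomologically induced from $\det^{t_1}\boxtimes\dots\boxtimes\det^{t_k}$, normalized so that its infinitesimal character is the multiset of all entries. The element $(1,-1)\in G_V$ acts by $(-1)^{2c+1-\dim V}$; for $V=0$ this is the definition. Empty blocks do not affect $A(\mathbf B)$.

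The following facts are known.

* Up to a twist by $\det^{1/2}$, the $A(\mathbf B)$ are the weakly fair modules $A_{\mathfrak q}(\lambda)$. Each is irreducible and unitary, or zero, and Trapa's algorithm decides which [V2, Ma, Tr].
* Fix the centres and lengths and vary the signatures. The nonzero $A(\mathbf B)$ are then pairwise inequivalent and, up to the same twist, form an Arthur packet. All packets of good parity arise in this way [MR1].
* Call $\mathbf B$ *regular* if its entries are distinct. The regular $A(\mathbf B)$ are nonzero and are the cohomological representations [VZ]. They exhaust the irreducible unitary representations with the infinitesimal character of a finite-dimensional representation [SR]. Such a representation determines $\mathbf B$, up to empty blocks and up to splitting definite blocks into singletons.

### 1.2. The branching problems

Let $e=\pm1$. Call $(V,W,e)$ *admissible* if $V=W$, or if $|\dim V-\dim W|=1$ and $\operatorname{sgn}V-\operatorname{sgn}W=e$. The pair $U(p,q)\supset U(p-1,q)$ has $e=1$.

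Let $\omega_V^{e}$ be the Weil representation of $G_V$ attached to a Hermitian line $\mathbb C_e$ of sign $e$ (see §2.2). For a unitary representation $\Pi$ of $G_V$, define a unitary representation of $G_W$ by
$$\mathsf S(\Pi)=\begin{cases}\Pi|_{G_W}&\dim V=\dim W+1,\\ \Pi\otimes\omega_V^{-e}&V=W,\\ \operatorname{Ind}_{G_V}^{G_W}\Pi&\dim V=\dim W-1.\end{cases}$$

For Casselman–Wallach representations $\Pi$ of $G_V$ and $\pi$ of $G_W$, let $m^e(\Pi,\pi)$ be the dimension of the space of continuous functionals on $\Pi\,\widehat\otimes\,\bar\pi$ invariant under the smaller group. When $V=W$, use $\Pi\,\widehat\otimes\,\bar\pi\,\widehat\otimes\,\omega_V^{-e}$ instead. Complex conjugation gives $m^e(\Pi,\pi)=m^{-e}(\pi,\Pi)$.

For irreducible representations $m^e\le1$ [SZ]. If they are unitary and $\dim V>\dim W$, then $m^e(\Pi,\pi)=\dim\operatorname{Hom}_{G_W}(\Pi^\infty,\pi^\infty)$.

**Definition.** Let $\mathbf B=(B_1,\dots,B_k)$ and $\mathbf B'=(B'_1,\dots,B'_k)$ be parameters of different classes. They form an *$e$-chain* if, for every $i$, the blocks $B_i$ and $B_i'$ have the same centre, their lengths differ by one, and
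$$\operatorname{sgn}B_i-\operatorname{sgn}B_i'=(-1)^{i-1}e.$$
We call $(B_i,B_i')$ a *link*, and the left side its *sign*. A link is *free* if $B_i$ is empty. The chain is *discrete* if every link with $|B'_i|>|B_i|$ is free and the free links have distinct centres.

### 1.3. Main theorems

Let $(V,W,e)$ be admissible.

**Theorem A (discrete spectrum).** *Let $\mathbf B$ be a parameter for $V$ without empty blocks, with $A(\mathbf B)\ne0$. The irreducible subrepresentations of $\mathsf S(A(\mathbf B))$ are exactly the nonzero $A(\mathbf B')$, where $\mathbf B'$ is a parameter for $W$ that forms a discrete $e$-chain with $\mathbf B$ after empty blocks are inserted in $\mathbf B$.*

Thus one shortens every block by one and inserts new singletons at distinct places, so that the signs alternate. In a restriction each component has multiplicity one, by [SZ].

**Theorem B (smooth branching).** *Let $\Pi$ and $\pi$ be irreducible unitary representations of $G_V$ and $G_W$.*

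1. *If $\Pi\cong A(\mathbf B)$ and $\pi\cong A(\mathbf B')$ for some $e$-chain $(\mathbf B,\mathbf B')$, then $m^e(\Pi,\pi)=1$.*
2. *If $\Pi$ and $\pi$ are cohomological and no such chain exists, then $m^e(\Pi,\pi)=0$.*

Both theorems rest on a computation of the big theta lift $\Theta_V^t$, defined in §2.2.

**Theorem C (big theta lifts).** *Let $l=\dim V-\dim X\ge0$ and $t\in\frac12\mathbb Z$. Put $a=t-\frac{l-1}2$ and $b=t+\frac{l-1}2$. Let $(\mathbf B_1,\mathbf B_2)$ be a parameter for $X$ of class $b$. Assume that the blocks of $\mathbf B_1$ have centres $\ge t$ and entries $\ge a$, and that those of $\mathbf B_2$ have centres $\le t$ and entries $\le b$. Then*
$$\Theta^t_V\big(A(\mathbf B_1,\mathbf B_2)\big)\cong A(\mathbf B_1,B,\bar{\mathbf B}_2),\qquad B=(t;p_0,q_0).$$
*Here $(p_0,q_0)$ is determined by the signature of $V$, and the right side means $0$ if $p_0<0$ or $q_0<0$.*

The conditions on entries follow from those on centres if all blocks have length at most $l+1$.

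### 1.4. Two consequences

Two Arthur parameters of good parity are *relevant* [GGP] if their blocks, empty ones allowed, can be matched in concentric pairs whose lengths differ by one. Theorem B(2) therefore proves the "period implies relevance" assertion of [GGP, Conjecture 7.1] for cohomological representations of these pairs of groups.

Gan, Gross and Prasad also ask which members of an entire Arthur packet are distinguished, and for the sum of the multiplicities. They make no prediction. At regular infinitesimal character the answer is as follows.

**Corollary D.** *Fix a relevant pair of good parity Arthur parameters of dimensions $n+1$ and $n$, with regular infinitesimal characters and matched lengths $(l_i,l'_i)$. A member $(A(\mathbf B),A(\mathbf B'))$ on $U(p,q)\times U(p-1,q)$ has $m^{+}=1$ if and only if $(\mathbf B,\mathbf B')$ itself is a $(+1)$-chain. The sum of the multiplicities over all members and all $(p,q)$ is $\prod_i\max(l_i,l_i')$.*

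Now let $2r<p$, $2s\le q$ and $k=r+s$. Every discrete series representation of $U(p,q)/\big(U(r,s)\times U(p-r,q-s)\big)$ has the form $\Pi(\mathbf a,\epsilon)=A(\mathbf B)$ [MR2]. Here $\mathbf B$ consists of the block $(0;p-2r,q-2s)$ and of singletons of sign $\epsilon_i$ at $\pm a_i$, where $a_1>\dots>a_k>0$. Define $\pi(\mathbf b,\eta)$ in the same way with $p-1$ in place of $p$.

**Corollary E.** *Suppose both representations are nonzero. Attach the sign $\epsilon_i$ to $a_i$ and the sign $-\eta_j$ to $b_j$, and list these $2k$ numbers in decreasing order. Then $\pi(\mathbf b,\eta)$ is a direct summand of $\Pi(\mathbf a,\epsilon)|_{U(p-1,q)}$ if and only if the signs read $+,-,\dots,+,-$.*

For $k=1$ the condition is $a>b$ or $a<b$, according to the sign. This is the main theorem of [ØS]. Corollary E also covers the singular parameters left open there.

### 1.5. Previous work and scope

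The tempered case is due to He [He], Beuzart-Plessis [BP] and Xue [X]. Beyond it, the known results for real unitary groups treat particular families:

* rank one symmetric spaces, by Ørsted and Speh [ØS];
* discretely decomposable restrictions, by Kobayashi and Oshima [KO, O];
* symmetric spaces of higher rank, for which Kobayashi and Speh have announced nonvanishing results [KS].

General stability and vanishing theorems under translation are proved in [HKS, KS]. For archimedean general linear groups, see [CC]. For $p$-adic classical groups, Chen, Chong and Wang [CCW] prove "relevance implies period" for L-packets, and the converse for co-tempered parameters, assuming some expected properties of packets.

Cases of Theorem C for the *small* theta lift are due to Li [Li2], Cossutta [Cos] and Ichino [Ic]. Loke and Ma [LM] proved irreducibility of the big lift in the stable range.

Our seesaw induction follows the idea of [GI, He, X], and the integrals in §6 are Li's [Li1]. The use of translation functors was suggested by [HKS, KS].

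We do not prove the converse of Theorem B(1) at general singular infinitesimal character, and we do not describe the continuous spectrum.

## 2. Background

### 2.1. Cohomological induction

We identify a $K$-type with its highest weight, written with a semicolon between the $U(p)$ and $U(q)$ coordinates.

A sequence of signatures $(p_i,q_i)$ defines a $\theta$-stable parabolic $\mathfrak l+\mathfrak u$. Let $\mathcal R(Z)$, for $Z=Z_1\boxtimes\dots\boxtimes Z_k$, denote normalized cohomological induction, and let $K_L=L\cap K$. Call $Z$ *good* if, for $i<j$, every entry of the infinitesimal character of $Z_i$ exceeds every entry of that of $Z_j$. We use four standard facts.

**(R1)** On good modules, $\mathcal R$ preserves irreducibility, can be performed in stages, and commutes with translation within the chamber. Moreover $\mathcal R(Z)$ is unitary if and only if $Z$ is [KV, V2].

**(R2)** Put $\mu^\#=\mu+\rho(\mathfrak u\cap\mathfrak p)-\rho(\mathfrak u\cap\mathfrak k)$. With $d_j=p_j-q_j$, this adds $\frac12(\sum_{j<i}d_j-\sum_{j>i}d_j)$ to the $U(p_i)$ coordinates and subtracts it from the $U(q_i)$ coordinates.

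Let $Z$ be good and irreducible. Every $K$-type of $\mathcal R(Z)$ is $\mu^\#$ plus a sum of roots of $\mathfrak u\cap\mathfrak p$, for some weight $\mu$ of $Z$. If a $K_L$-type $\mu$ has the central character of $Z$ and $\mu^\#$ is dominant, then $[\mathcal R(Z):\mu^\#]=[Z:\mu]$ [KV, Ch. V].

**(R3)** Let $M$ be irreducible, with infinitesimal character $\lambda_1>\dots>\lambda_n$ having integral differences. Let $\zeta\in\mathbb Z^n$ be dominant, and let $M_N$ be the translate of $M$ to $\lambda+N\zeta$. On the Cartan subalgebra of the Langlands parameter of $M$, the Cartan involution acts by a permutation $\vartheta$ of the coordinates. Let $\xi$ be the $K$-dominant conjugate of $\frac12(\zeta+\vartheta\zeta)$.

The lowest $K$-types of $M_N$ are $N\xi+O(1)$. If $\vartheta\zeta=\zeta$, then $M=\mathcal R(Z)$ with $Z$ good and irreducible, for the parabolic defined by $\xi$ [V1, Chs. 6–8; KV, Ch. XI].

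**(R4)** A regular $A(\mathbf B)$ is the only irreducible module that has its infinitesimal character, contains its lowest $K$-type, and has all $K$-types among those of $A(\mathbf B)$ [VZ, Theorem 5.3].

### 2.2. Theta lifts

Let $V$ and $X$ have signatures $(p,q)$ and $(r,s)$, and dimensions $n$ and $n'$. Choose orthogonal bases $v_i$ and $f_\alpha$ with norms $\epsilon_i,\epsilon_\alpha=\pm1$. Let $\omega=\omega_{V,X}$ be the unitary Fock module of the Weyl algebra on generators $x_{i\alpha},\partial_{i\alpha}$, with $x_{i\alpha}^*=\epsilon_i\epsilon_\alpha\partial_{i\alpha}$. The two Lie algebras act by
$$E_{ij}=\sum_\alpha x_{i\alpha}\partial_{j\alpha}+\tfrac{n'}2\delta_{ij},\qquad E'_{\alpha\beta}=\sum_i x_{i\alpha}\partial_{i\beta}+\tfrac n2\delta_{\alpha\beta}.$$
The elements $(1,-1)$ of $G_V$ and $G_X$ act by $(-1)^{n'}$ and $(-1)^n$. This construction is symmetric in $V$ and $X$, and it turns orthogonal sums into tensor products. Put $\omega_V^e=\omega_{V,\mathbb C_e}$; its complex conjugate is $\omega_V^{-e}$.

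Put $\omega^t=\omega\otimes(\det^t\boxtimes\det^t)$. For a Harish-Chandra module $M$ of $G_X$, define
$$\Theta_V^t(M)=(\omega^t\otimes M^\vee)_{\mathfrak g_X,K_X}.$$
We usually omit $t$.

For irreducible $\sigma$, the module $\Theta_V(\sigma)$ has finite length. If nonzero, it has a unique irreducible quotient $\theta_V(\sigma)$, and $\theta_X\theta_V(\sigma)=\sigma$ [Ho]. If $n\ge n'$, the infinitesimal character on the $V$ side is that on the $X$ side together with $a,a+1,\dots,b$, in the notation of Theorem C [Pr].

Define $\Theta^\infty_V(\sigma)$ in the same way using smooth vectors and Hausdorff coinvariants. Its Harish-Chandra module is a quotient of $\Theta_V(\sigma)$, and is nonzero whenever $\Theta_V(\sigma)$ is [BS].

For the rest of §2 and in §§3–4 we twist so that $t=0$.

For partitions $\alpha,\beta$, write $[\alpha,\beta]=(\alpha_1,\alpha_2,\dots,0,\dots,0,\dots,-\beta_2,-\beta_1)$. By Kashiwara–Vergne [KaV], as a module for $K_V\times G_X$,
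$$\omega=\bigoplus\tau\boxtimes\big(L(\kappa^+)\otimes L(\kappa^-)\big),$$
where
$$\tau=\big([\alpha,\beta]+\tfrac{r-s}2;\ [\gamma,\delta]-\tfrac{r-s}2\big),$$
$$\kappa^+=\big([\alpha,0]+\tfrac p2;\ [0,\beta]-\tfrac p2\big),\qquad \kappa^-=\big([0,\delta]-\tfrac q2;\ [\gamma,0]+\tfrac q2\big).$$
The sum runs over all partitions for which these expressions make sense. The modules $L(\kappa^\pm)$ are the irreducible quotients of the generalized Verma modules $M(\kappa^\pm)\cong S(\mathfrak p^\pm)\otimes\kappa^\pm$.

By the Poincaré–Birkhoff–Witt theorem, $M(\kappa^+)\otimes M(\kappa^-)\cong U(\mathfrak g_X)\otimes_{U(\mathfrak k_X)}(\kappa^+\otimes\kappa^-)$. Hence, as in [Ho],
$$[\Theta_V(\sigma):\tau]=\dim\operatorname{Hom}\big(L(\kappa^+)\otimes L(\kappa^-),\sigma\big)\le\dim\operatorname{Hom}_{K_X}(\kappa^+\otimes\kappa^-,\sigma).\tag{2.1}$$

Let $h_{i,j}$ be the sum of the first $i$ coordinates before the semicolon and the first $j$ after it. On every constituent of $\kappa^+\otimes\kappa^-$, its value is at most
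$$h_{i,j}(\kappa^++\kappa^-)=\sum_{k\le i}\alpha_k+\sum_{k\le j}\gamma_k-\sum_{k>r-i}\delta_k-\sum_{k>s-j}\beta_k+\tfrac{(p-q)(i-j)}2.\tag{2.2}$$
Neither formula assumes $n\ge n'$.

## 3. Theta lifts commute with translation

Regard an infinitesimal character $\lambda$ as the formal sum of its entries. Let $\mathbf c$ be a multiset of $k$ numbers. If $M$ has generalized infinitesimal character $\lambda$, let $T^+_{\mathbf c}M$ be the primary component of $M\otimes V^{\otimes k}$ for
$$\lambda+\sum_{c\in\mathbf c}\big([c+1]-[c]\big).$$
This character determines $\mathbf c$. So $T^+_{\mathbf c}$ is the direct sum of the functors $T^+_{c_k}\cdots T^+_{c_1}$ over the distinct orderings of $\mathbf c$.

Let $\Lambda^+_{\mathbf c}M$ be the corresponding component of $M\otimes\Lambda^kV$. Define $T^-_{\mathbf c}$ and $\Lambda^-_{\mathbf c}$ using $V^*$ and $c-1$.

**Lemma 1.** *Let $l=n-n'$, of either sign. If $\pm\frac{l-1}2\notin\mathbf c$, then*
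$$T^\pm_{\mathbf c}\Theta_V(M)\cong\Theta_V(T^\pm_{\mathbf c}M),\qquad \Lambda^\pm_{\mathbf c}\Theta_V(M)\cong\Theta_V(\Lambda^\pm_{\mathbf c}M).$$

*Proof.* Define maps $\mathsf x:\omega\otimes V\to\omega\otimes X^*$ and $\mathsf d:\omega\otimes X^*\to\omega\otimes V$ by
$$\mathsf x(\phi\otimes v_i)=\sum_\alpha x_{i\alpha}\phi\otimes f_\alpha^*,\qquad \mathsf d(\phi\otimes f^*_\alpha)=\sum_j\partial_{j\alpha}\phi\otimes v_j.$$
They are equivariant for both groups, and they are adjoint for the invariant Hermitian forms. They induce maps between $\Theta_V(M)\otimes V$ and $\Theta_V(M\otimes X)$.

Put $\Omega=\sum E_{ij}\otimes E_{ji}$ and $D=\Omega+\frac{n-1}2$. Define $\Omega'$ and $D'$ in the same way for $X$. The formula for the Casimir eigenvalue shows that $T_c^+$ is the generalized $c$-eigenspace of $D$, respectively $D'$.

The commutation relations give
$$\mathsf d\mathsf x=\Omega+\tfrac{n'}2,\qquad \mathsf x\mathsf d=-\Omega'-\tfrac n2 .$$
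On the $\mathfrak g_X$-coinvariants of $\omega\otimes X^*\otimes M^\vee$ we have $\Omega'_{12}+n'+\Omega'_{23}=0$, because the Casimir element acts on $X^*$ by $n'$. Also, $\Omega'_{23}$ is the transpose of $\Omega'$ on $M\otimes X$. The induced maps therefore satisfy
$$\mathsf d\mathsf x=D-\tfrac{l-1}2,\qquad \mathsf x\mathsf d=\Theta_V(D')-\tfrac{l-1}2 .$$
For $c\ne\frac{l-1}2$, both maps thus restrict to isomorphisms between the generalized $c$-eigenspaces.

Iterating gives isomorphisms $\mathsf x^{(k)}$ and $\mathsf d^{(k)}$ between $T^+_{\mathbf c}\Theta_V(M)$ and $\Theta_V(T^+_{\mathbf c}M)$. They are $S_k$-equivariant, since the $x_{i\alpha}$ commute with each other and so do the $\partial_{i\alpha}$. Taking alternating parts gives the statement for $\Lambda^+_{\mathbf c}$.

For the minus sign, repeat the calculation after substituting $x\mapsto\partial$ and $\partial\mapsto-x$. This sends $E_{ij}$ to $-E_{ji}$. ∎

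The next lemma is a case of Vogan's translation principle in the weakly fair range.

**Lemma 2.** *Obtain $\mathbf B^\dagger$ from $\mathbf B$ by adding $1$ to the first $i$ centres, and let $\mathbf c$ be the multiset of entries of the raised blocks. Then $\Lambda^-_{\mathbf c}A(\mathbf B^\dagger)=A(\mathbf B)$. The same holds with $\Lambda^+_{\mathbf c}$ when the last $i$ centres are lowered by $1$.*

*Proof.* Tensoring with $\Lambda^kV^*$ commutes with the cohomological induction functors. As a module for the parabolic, $\Lambda^kV^*$ is filtered by the modules $\boxtimes_j\Lambda^{k_j}V_j^*$, where $\dim V_j=|B_j|$. Such a piece lowers the $k_j$ smallest entries of the $j$-th block.

The piece has the required infinitesimal character only if two multisets agree: the entries not lowered in the blocks $j\le i$, and the entries lowered in the blocks $j>i$. If they are nonempty, the first has mean at least $t_i+1$ and the second has mean at most $t_i$. So both are empty. Only one piece contributes, and it gives $A(\mathbf B)$. The second statement is dual. ∎

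## 4. Proof of Theorem C

Let $l\ge0$, $b=-a=\frac{l-1}2$ and $J=\{a,a+1,\dots,b\}$. We first consider an infinitesimal character $\lambda'$ of $G_X$ with distinct entries in $b+\mathbb Z$, none of them in $J$. Let $u$ be the number of entries above $b$, and put $\lambda=\lambda'\cup J$.

For both groups, let $\zeta$ be $1$ on the entries above $b$, $0$ on $J$, and $-1$ on the entries below $a$. The equivalence $M\mapsto M_N$ of (R3) is a composite of functors $T^+_c$ with $c>b$ and $T_c^-$ with $c<a$. By Lemma 1 it commutes with both $\Theta_V$ and $\Theta_X$. So we may study composition factors by letting $N\to\infty$.

**Proposition 3.** *Let $\sigma=\mathcal R(\sigma_1\boxtimes\sigma_2)$ be irreducible, with infinitesimal character $\lambda'$ and weights in $\frac n2+\mathbb Z$. Suppose $\sigma_1$ carries exactly the entries above $b$. Let $(r_i,s_i)$ be the signature for $\sigma_i$, and put $(p_0,q_0)=(p-r_1-s_2,\ q-s_1-r_2)$.*

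*If $p_0<0$ or $q_0<0$, then $\Theta_V(\sigma)=0$. Otherwise every composition factor of $\Theta_V(\sigma)$ is $\mathcal R(Z)$, with $Z$ good and irreducible for the signatures $(r_1,s_1),(p_0,q_0),(s_2,r_2)$. The sum of these $Z$ has the same $K_L$-multiplicities as $\sigma_1\boxtimes1\boxtimes\sigma_2$.*

Here $U(s_2,r_2)$ is identified with $U(r_2,s_2)$ by negating the form.

*Proof.* **Step 1: the composition factors.** Put $h=h_{r_1,s_1}$. By (R2), every $K_X$-type of $\sigma_N$ satisfies $h\ge h_N$. Here $h_N=uN+O(1)$ is the value of $h$ on the $\#$-shifted weights of the inducing module.

Let $\Pi$ be a composition factor of $\Theta_V(\sigma)$, and let $\xi$ be as in (R3). Apply (2.1) and (2.2) to a lowest $K$-type of $\Pi_N$, divide by $N$, and let $N\to\infty$. This gives
$$\sum_{k\le\min(r_1,p)}\max(\xi_k,0)+\sum_{k\le\min(s_1,q)}\max(\xi_{p+k},0)\ \ge\ u=r_1+s_1 .$$
All coordinates of $\xi$ are at most $1$. So $\xi$ has at least $r_1$ coordinates equal to $1$ before the semicolon, and at least $s_1$ after it.

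But $\frac12(\zeta+\vartheta\zeta)$ has at most $u$ coordinates equal to $1$, with equality only if $\vartheta$ preserves the set where $\zeta=1$. The same argument with the last coordinates shows that $\vartheta$ preserves the set where $\zeta=-1$, and that this set has signature $(s_2,r_2)$. Hence $p_0,q_0\ge0$, and $\Pi=\mathcal R(Z)$ by (R3).

**Step 2: an upper bound.** Let $\mu=\mu_1\boxtimes\mu_0\boxtimes\mu_2$ be a $K_L$-type with the central character prescribed by $\lambda$. In particular, the coordinates of $\mu_0$ sum to $0$. For large $N$, the weight $\tau=(\mu+N\zeta)^\#$ is dominant, and (R2) gives
$$\sum_Z[Z:\mu]=[\Theta_V(\sigma_N):\tau].$$
We may assume that $\tau$ has the form given in §2.2. Otherwise this multiplicity is zero, and $\mu$ does not occur in $\sigma_1\boxtimes1\boxtimes\sigma_2$.

Put $d_1=r_1-s_1$, $d_2=r_2-s_2$ and $d_0=p_0-q_0$. The $\#$-shifts on the $U(p)$ coordinates are
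$$\tfrac12(d_2-d_0),\qquad\tfrac12(d_1+d_2),\qquad\tfrac12(d_1+d_0).$$
Those on the $U(r)$ coordinates are $-\frac12d_2$ and $\frac12d_1$. Also $r-s=d_1+d_2$ and $p-q=d_1+d_0-d_2$.

It follows that $\alpha,\beta,\gamma,\delta$ have respectively $r_1,s_2,s_1,r_2$ parts of size $N+O(1)$. Their remaining parts are the absolute values of the nonzero coordinates of $\mu_0$. If $\mu_0=0$, comparison of the shifts gives
$$\kappa^++\kappa^-=(\mu_1\boxtimes\mu_2+N\zeta)^\#.\tag{4.1}$$
In general, (2.2) shows that $h(\kappa^++\kappa^-)$ is $h_N$ plus the sum of the negative coordinates of $\mu_0$. So the multiplicity vanishes unless $\mu_0=0$.

Suppose $\mu_0=0$. The top $h$-eigenspaces of $\kappa^+$ and $\kappa^-$ are irreducible modules for $U(r_1)\times U(r_2)\times U(s_1)\times U(s_2)$. On each factor one of the two acts by a character, so their tensor product is irreducible. Hence the only constituent of $\kappa^+\otimes\kappa^-$ with $h\ge h_N$ is the Cartan product (4.1). By (R2), the right side of (2.1) equals $[\sigma_1\boxtimes\sigma_2:\mu_1\boxtimes\mu_2]$.

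**Step 3: equality in (2.1).** Keep $\mu_0=0$. Let $L(\kappa)$ be a composition factor of the kernel of $M(\kappa^+)\to L(\kappa^+)$. Then $\kappa\subset\kappa^+\otimes S^j(\mathfrak p^+)$ for some $j>0$. By the Littlewood–Richardson rule, in passing from $\kappa^+$ to $\kappa$ every $U(r)$ coordinate weakly increases. Every $U(s)$ coordinate weakly decreases, by $j$ in total.

The two modules have the same infinitesimal character. Its entries near $N$ come from the first $r_1$ coordinates, which can only increase, so these coordinates are unchanged. Likewise the last $s_2$ coordinates are unchanged. The whole decrease thus occurs in the first $s_1$ coordinates of $U(s)$, and $h(\kappa)=h(\kappa^+)-j$. Therefore
$$\operatorname{Hom}\big(L(\kappa)\otimes M(\kappa^-),\sigma_N\big)\subset\operatorname{Hom}_{K_X}(\kappa\otimes\kappa^-,\sigma_N)=0 .$$
The same argument applies to $M(\kappa^-)$, with $U(r)$ and $U(s)$ exchanged. So every map $M(\kappa^+)\otimes M(\kappa^-)\to\sigma_N$ factors through $L(\kappa^+)\otimes L(\kappa^-)$. Thus (2.1) is an equality. ∎

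*Proof of Theorem C.* First suppose the parameter is regular and has no entry in $J$. Apply Proposition 3 with $\sigma_i=A(\mathbf B_i)$. If $p_0,q_0\ge0$, some $Z$ contains the lowest $K_L$-type of $\sigma_1\boxtimes1\boxtimes\sigma_2$. By (R4) it is isomorphic to that module, and the multiplicities leave no room for another $Z$. The theorem follows by induction in stages.

In general, we reach this case by repeatedly raising initial blocks of $\mathbf B_1$ and lowering final blocks of $\mathbf B_2$. By Lemma 2, each move is undone by a functor $\Lambda^\mp_{\mathbf c}$, with the same $\mathbf c$ for $A(\mathbf B_1,\mathbf B_2)$ and for $A(\mathbf B_1,B,\bar{\mathbf B}_2)$. For $\Lambda^-_{\mathbf c}$, all elements of $\mathbf c$ are at least $a+1$. For $\Lambda^+_{\mathbf c}$, they are at most $b-1$. So these functors commute with $\Theta_V$ by Lemma 1. ∎

We also need to lift in the opposite direction.

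**Proposition 4.** *Let $\Pi=A(\mathbf B)$, with $\mathbf B$ a regular parameter for $V$ whose blocks have length at most $l+1$. Suppose $\Theta_X(\Pi)\ne0$. Then*
$$\Pi\cong A(\mathbf C_1,B,\bar{\mathbf C}_2),\qquad \Theta_X(\Pi)\cong A(\mathbf C_1,\mathbf C_2),$$
*for some regular parameters, where $B$ has centre $t$ and length $l$.*

*Proof.* Nonvanishing forces the class of $\mathbf B$ to be $b$ and its infinitesimal character to be $\lambda'\cup J$, as above. No block contains both $a-1$ and $b+1$. So we can cut $\mathbf B$ in two, with all entries above $b$ in the first part and all entries below $a$ in the second.

Let $(i,j)$ be the signature of the first part. By (R1) and (R2), every $K_V$-type of $\Pi_N$ satisfies $h_{i,j}\ge uN-O(1)$.

Apply (2.1) and (2.2) with $V$ and $X$ exchanged. For every composition factor of $\Theta_X(\Pi)$, the positive coordinates of $\xi$ sum to at least $u$. On the $X$ side $\zeta$ takes only the values $\pm1$, so this forces $\vartheta\zeta=\zeta$.

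Proposition 3 therefore applies to $\sigma=\theta_X(\Pi)$. It shows that $\Pi=\mathcal R(Z_1\boxtimes1\boxtimes Z_2)$. By (R1) the $Z_i$ are unitary. By [SR], $Z_1=A(\mathbf C_1)$ and $Z_2=A(\bar{\mathbf C}_2)$ for regular parameters $\mathbf C_i$. Theorem C and Howe duality give $\sigma=A(\mathbf C_1,\mathbf C_2)$.

Now repeat Steps 1 and 2 with $V$ and $X$ exchanged. Step 1 shows that every composition factor of $\Theta_X(\Pi)$ is $\mathcal R(Z')$ for the same parabolic as $\sigma$. In Step 2, take $\tau=(\mu_1\boxtimes\mu_2+N\zeta)^\#$. The only constituent of $\kappa^+\otimes\kappa^-$ that can occur in $\Pi_N$ is again the Cartan product, which is now $(\mu_1\boxtimes0\boxtimes\mu_2+N\zeta)^\#$. Thus
$$\sum_{Z'}[Z':\mu_1\boxtimes\mu_2]\le[Z_1\boxtimes Z_2:\mu_1\boxtimes\mu_2].$$
The factor $\sigma$ alone attains this bound. So it is the only composition factor. ∎

## 5. Proof of Theorem B

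We say that admissible triples $(V,W,e)$ and $(X,Y,e)$ form a *seesaw* if $\dim V-\dim W=\dim X-\dim Y+1$. There are two possibilities:

* (i) $V=W\oplus\mathbb C_e$ and $Y=X$;
* (ii) $V=W$ and $Y=X\oplus\mathbb C_{-e}$.

For irreducible unitary $\sigma$ of $G_X$ and $\pi$ of $G_W$, and for any $t$, we have
$$m^e(\Theta_V^\infty\sigma,\pi)=m^e(\sigma,\Theta_Y^\infty\pi).\tag{5.1}$$
Indeed, in case (i) we have $\omega^t_{V,X}=\omega^t_{W,X}\otimes\omega_X^e$. Both sides then count the $G_W\times G_X$-invariant functionals on $\omega^t_{V,X}\,\widehat\otimes\,\bar\pi\,\widehat\otimes\,\bar\sigma$. Case (ii) follows from case (i) and the symmetry of $m^e$.

**Lemma 5.** *In a seesaw, let $(\mathbf D_1,\mathbf D_2)$ and $(\mathbf D'_1,\mathbf D'_2)$ be parameters for $X$ and $Y$. Let $(\mathbf D_1,B,\bar{\mathbf D}_2)$ and $(\mathbf D'_1,B',\bar{\mathbf D}'_2)$ be parameters for $V$ and $W$. Suppose that $\mathbf D_1$ and $\mathbf D_1'$ both have $j$ blocks, and that $B$ and $B'$ have the same centre. Then the first pair is an $e$-chain if and only if the second is.*

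*Proof.* The later links change both their sign and the parity of their position. Also $|B|=|B'|+1$. So it suffices to compute the sign of $(B,B')$ when the first pair is a chain.

We have $(\operatorname{sgn}V-\operatorname{sgn}W)+(\operatorname{sgn}X-\operatorname{sgn}Y)=e$. The later links cancel in this sum. Hence
$$\operatorname{sgn}B-\operatorname{sgn}B'=e-2\sum_{i\le j}(-1)^{i-1}e=(-1)^je.\qquad∎$$

**Padding.** Consider a seesaw with $Y=W$, and nonzero modules $A(\mathbf B)$ for $X$ and $A(\mathbf B')$ for $W$, of different classes. Take $t$ in the class of $\mathbf B$, far below all entries. By Theorem C, $\Theta_VA(\mathbf B)=A(\mathbf B,B_0)$ for a singleton $B_0$ at $t$, and $\Theta_WA(\mathbf B')=A(\mathbf B')$. The module $A(\mathbf B,B_0)$ is nonzero by (R1). By (5.1),
$$m^e\big(A(\mathbf B,B_0),A(\mathbf B')\big)=m^e\big(A(\mathbf B),A(\mathbf B')\big).\tag{5.2}$$

*Proof of Theorem B.* Write $\Pi=A(\mathbf B)$ and $\pi=A(\mathbf B')$. In part (1) use the given chain. In part (2) use regular parameters, assume $m^e(\Pi,\pi)\ne0$, and seek a chain. The action of $(1,-1)$ then shows that the classes differ.

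We induct on $\dim V+\dim W$; the case $V=W=0$ is trivial. Let $l$ be the largest length of a block on either side. After exchanging the sides and negating $e$ if necessary, one of the following two cases holds.

**Case 1: $\dim V\ge\dim W$ and $\mathbf B=(\mathbf B_1,B,\mathbf B_2)$ with $|B|=l$.** Let $t$ be the centre of $B$, and let $\sigma=A(\mathbf B_1,\bar{\mathbf B}_2)$, a module for a group $G_X$. Complete to a seesaw, so that $\dim W-\dim Y=l-1$. By Theorem C, $\Pi=\Theta_V(\sigma)$. In particular $\sigma\ne0$, and
$$m^e(\Pi,\pi)=m^e(\sigma,\Theta_Y^\infty\pi).$$

*Part (1).* Write $\mathbf B'=(\mathbf B_1',B',\mathbf B_2')$, where $B'$ is linked to $B$. Put $\rho=A(\mathbf B'_1,\bar{\mathbf B}'_2)$. All lengths are at most $l=|B'|+1$, so Theorem C gives $\pi=\Theta_W(\rho)$. Hence $\rho$ is nonzero and is a quotient of $\Theta^\infty_Y\pi$. By Lemma 5 and induction, $m^e(\sigma,\rho)\ne0$. So $m^e(\Pi,\pi)\ne0$.

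*Part (2).* Here $\Theta_Y\pi\ne0$. By Proposition 4, applied with $l-1$, the module $\rho=\Theta_Y\pi$ is irreducible and cohomological. By induction, $(\sigma,\rho)$ is given by a chain $(\mathbf D,\mathbf D')$. Split this chain into the links with centre $>t$ and the rest.

Let $a,\dots,b$ be the entries of $B$. Since $\mathbf B$ is regular, no block of $\mathbf D$ contains any of them. No block of $\mathbf D'$ contains both $a-\frac12$ and $b+\frac12$, since its partner would then contain $a$. As blocks are symmetric about their centres, both split parameters satisfy the hypotheses of Theorem C. Therefore
$$\Pi=A(\mathbf D_1,C,\bar{\mathbf D}_2),\qquad \pi=A(\mathbf D'_1,C',\bar{\mathbf D}'_2),$$
with $C$ and $C'$ centred at $t$. This is an $e$-chain by Lemma 5.

**Case 2: $\dim V=\dim W-1$, and only $\mathbf B$ has a block of length $l$.** Then $l\ge2$. Pad $\mathbf B$ as in (5.2). The padded pair falls under Case 1. That argument uses the induction hypothesis only in total dimension $\dim V+\dim W+2-2l$, so the theorem holds for the padded pair.

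For part (1), appending the link $(B_0,\emptyset)$ to the chain gives a chain, and (5.2) finishes the proof.

For part (2), any chain for the padded pair ends with a singleton link at $t$. Deleting it leaves a chain $(\mathbf D,\mathbf D')$ for $(V,W)$ with $A(\mathbf D')=\pi$. By Theorem C, $\Theta_WA(\mathbf D)=\Theta_W\Pi$. So $A(\mathbf D)=\Pi$ by Howe duality. ∎

The same argument recovers the sign rule of He and Xue in our normalization.

**Lemma 6.** *Let $\mathbf B$ and $\mathbf B'$ consist of singletons, have different classes, and give nonzero modules. Then $m^e(A(\mathbf B),A(\mathbf B'))\ne0$ if and only if pairing each singleton with an empty block gives an $e$-chain.*

*Proof.* Sufficiency is Theorem B(1). For necessity, argue as in Case 1 with $l=1$. Now $\dim Y=\dim W$, so Theorem C computes $\Theta_Y\pi$ directly. When nonzero, it is $A(\mathbf B_1',\bar{\mathbf B}_2')$, where $\mathbf B'$ is split at $t$. Conclude by induction and Lemma 5. ∎

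## 6. Theta lifts of Hilbert spaces

### 6.1. The construction

For $g\in G_V$, let $x_1\ge x_2\ge\dots>0$ be the positive logarithms of its singular values. Put
$$|g|=\sum x_i,\qquad \varrho_V(g)=\sum(n+1-2i)x_i.$$
In Cartan coordinates, Haar measure has density $O(e^{2\varrho_V})$.

For $k\ge0$, call a unitary representation $\mathcal H$ *$k$-bounded* if, for every $\varepsilon>0$ and all vectors $v,v'$,
$$\int_{K\times K}|\langle k_1gk_2v,v'\rangle|\,dk_1dk_2\le C_\varepsilon\, e^{-\varrho_V(g)+(k+\varepsilon)|g|}\,\|v\|\|v'\| .$$
By Cowling's theorem [Cow], applied to the spherical function with parameter $(k+\varepsilon)(1,\dots,1)$, it suffices to check this on a dense subspace. There the constants may depend on the vectors.

For $(g,g')\in G_V\times G_X$ and $z>0$, let $P(z)$ and $Q(z)$ count the logarithms of singular values of $g$ and $g'$ that exceed $z$. Then
$$|g|=\int_0^\infty P\,dz,\qquad\varrho_V(g)=\int_0^\infty P(n-P)\,dz.$$
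The standard estimate for the Weil representation [Li1, §3] bounds its smooth matrix coefficients by $\exp(-\frac12\sum|x_i-y_j|)$. Here $x_i$ and $y_j$ run over all $n$, respectively $n'$, logarithms of singular values. Equivalently, for a continuous seminorm $\nu$,
$$|\langle\omega(g,g')\phi,\phi'\rangle|\le\nu(\phi)\nu(\phi')\exp\Big(-\int_0^\infty\big[P(n'-Q)+Q(n-P)\big]dz\Big).\tag{6.1}$$

Let $l=n-n'\ge0$, and let $\mathcal H$ be an $l$-bounded representation of $G_X$. Following [Li1], define a Hermitian form on $\omega^{t,\infty}\otimes\bar{\mathcal H}$ by
$$I_{\mathcal H}(\phi\otimes\bar v,\phi'\otimes\bar v')=\int_{G_X}\langle\omega^t(g')\phi,\phi'\rangle\,\overline{\langle g'v,v'\rangle}\,dg'.$$
We have $\varrho_X(g')\le(n'-1)|g'|$. So, after averaging over $K_X\times K_X$, the integrand times the Haar density is $O(e^{-(1-\varepsilon)|g'|})$. The integral thus converges absolutely and is continuous in all four vectors.

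If $I_{\mathcal H}$ is semidefinite, of either sign, its separated completion is a unitary representation $\widehat\theta_V(\mathcal H)$ of $G_V$. This construction respects orthogonal direct sums. For irreducible $\sigma$, the restriction of $I_\sigma$ to $K$-finite vectors factors through $\Theta_V(\sigma)$.

**Lemma 7.** *If $\pi\subset\widehat\theta_V(\mathcal H)$ is irreducible, then $\theta_X(\pi)$ is nonzero and is a subrepresentation of $\mathcal H$.*

*Proof.* For $\phi\in\omega^{t,\infty}$ and $w\in\pi$, continuity gives a vector $v_{\phi,w}\in\mathcal H$ with
$$\langle\phi\otimes\bar v,w\rangle=\langle v_{\phi,w},v\rangle\qquad(v\in\mathcal H).$$
The map $\phi\otimes\bar w\mapsto v_{\phi,w}$ is nonzero, continuous, $G_X$-equivariant and $G_V$-invariant. On $K$-finite vectors it gives a nonzero map $\Theta_X(\pi)\to\mathcal H^\infty$. Its image is unitary and of finite length, hence semisimple, hence equal to $\theta_X(\pi)$. The closure of the image is the required subrepresentation. ∎

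### 6.2. Convergence and nonvanishing

**Proposition 8.** *Let $l\ge1$. Suppose $\sigma=A(\mathbf B)$ is nonzero and all blocks of $\mathbf B$ have length at most $l$.*

1. *The representation $\sigma$ is $(l-1)$-bounded.*
2. *If $\dim V-\dim X=l$ and $\mathbf B$ has class $t+\frac{l-1}2$, then $\widehat\theta_V(\sigma)$ is defined and is the unitary completion of $\Theta_V(\sigma)$.*

*Proof.* We induct on the number $j$ of nonempty blocks. Statement (1) is trivial for $j=0$.

**(1) for $j$ implies (2) for $j$.** Take $t=0$. By Theorem C, $\Theta_V(\sigma)$ is irreducible and unitary, or zero. So $I_\sigma$ is a real multiple of its inner product. We must show that $I_\sigma\ne0$ when $\Theta_V(\sigma)\ne0$.

First suppose that $\mathbf B$ is regular and has been translated by a large $N$, as in §4. By (4.1), the lowest $K_X$-type of $\sigma$ occurs in $\omega$ as a Cartan product in some $\kappa^+\otimes\kappa^-$. Let $\Phi_\sigma(g')$ and $\Phi_\omega(g')$ be the compressions of the two representations to this $K_X$-type.

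For $g'\in\exp\mathfrak p_0$, the operator $\Phi_\sigma(g')$ is positive definite, by Sun's theorem on lowest $K$-types of cohomological representations [Su].

The operator $\Phi_\omega(g')$ is also positive definite. Indeed, the compression of $L(\kappa^\pm)$ to $\kappa^\pm$ is $\kappa^\pm$ evaluated at the $K_{\mathbb C}$-component of $g'$ in a Harish-Chandra decomposition, and that component lies in $\exp(i\mathfrak k_0)$. Tensor products and compressions preserve positivity.

The function $\operatorname{tr}(\Phi_\omega\Phi_\sigma^*)$ is $K_X$-biinvariant, so it is positive everywhere. Its integral is a value of $I_\sigma$. Hence $I_\sigma\ne0$.

For general $\mathbf B$, follow the moves in the proof of Theorem C. Suppose $\sigma=\Lambda^+_{\mathbf c}\sigma^\dagger$ and the claim is known for $\sigma^\dagger$; the case of $\Lambda^-_{\mathbf c}$ is the same. Let $k$ be the size of $\mathbf c$.

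The module $M=\sigma^\dagger\otimes\Lambda^kX$ has a nondegenerate invariant Hermitian form. Since $\|\Lambda^kg'\|\le e^{|g'|}$ and $\sigma^\dagger$ is $(l-1)$-bounded, the integral defining $I_M$ converges absolutely. The maps of Lemma 1 are equivariant and adjoint, so
$$I_M(\mathsf x^{(k)}y,y')=\big(I_{\sigma^\dagger}\otimes\langle\ ,\ \rangle_{\Lambda^kV}\big)(y,\mathsf d^{(k)}y').$$

Primary components with distinct real infinitesimal characters are orthogonal. So the form on the right is nondegenerate on $\Lambda_{\mathbf c}^+\Theta_V(\sigma^\dagger)$. For the same reason, $I_M$ restricts on $\Theta_V(\sigma)$ to a nonzero multiple of $I_\sigma$. By Lemma 1, $\mathsf x^{(k)}$ and $\mathsf d^{(k)}$ are isomorphisms between these two spaces. Hence $I_\sigma\ne0$.

**(1) and (2) for $j$ imply (1) for $j+1$.** Let $\Pi$ have $j+1$ blocks. We may assume the longest has length exactly $l$. By Theorem C and (2), $\Pi=\widehat\theta_V(\sigma)$ with $\sigma$ an $(l-1)$-bounded representation.

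Put $k=l-1+\varepsilon$, where $0<\varepsilon<1$. By (6.1), a matrix coefficient of $\Pi$ between elementary tensors, multiplied by $e^{\varrho_V(g)-k|g|}$, is at most a constant times
$$\int\exp\Big(\int_0^\infty F\,dz\Big)dy.$$
Here $y$ runs over the Cartan coordinates of $g'$, and
$$\begin{aligned}F&=-P(n'-Q)-Q(n-P)+Q(n'-Q)+kQ+P(n-P)-kP\\&=(1-\varepsilon)(P-Q)-(P-Q)^2\ \le\ -\varepsilon|P-Q|.\end{aligned}$$
The inequality holds because $P-Q$ is an integer. Finally $\int|P-Q|\,dz=\sum|x_i-y_i|$, where both decreasing sequences of positive logarithms are padded with zeros. So the integral over $y$ is bounded independently of $g$. ∎

### 6.3. The unitary seesaw

First we express induction as a restriction. Let $\dim W=\dim V+1$, and put $V^+=V\oplus\mathbb C_+\oplus\mathbb C_-=W\oplus\mathbb C_e$. Take $t$ in the class of $\mathbf B$, far below its entries. Let $+_t$ and $-_t$ be the two singletons at $t$. Then
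$$\operatorname{Ind}_{G_V}^{G_W}A(\mathbf B)\cong\big(A(\mathbf B,+_t,-_t)\oplus A(\mathbf B,-_t,+_t)\big)\big|_{G_W}.\tag{6.2}$$

Indeed, the direct sum is the representation of $G_{V^+}$ parabolically induced from the representation $(z/|z|)^{2t}\boxtimes A(\mathbf B)$ of $\mathbb C^\times\times G_V$ [Ma]. By Witt's theorem, $G_W$ is transitive on the isotropic lines not contained in $W$. These lines form a set of full measure, and the stabilizer is $G_V$. Mackey's restriction formula gives (6.2).

**Lemma 9.** *In a seesaw with $l=\dim V-\dim X\ge1$, let $\sigma$ be as in Proposition 8(2). Then $\widehat\theta_W(\mathsf S\sigma)$ is defined, and*
$$\mathsf S\big(\widehat\theta_V\sigma\big)\cong\widehat\theta_W(\mathsf S\sigma).$$

*Proof.* The representation $\mathsf S\sigma$ is $(l-1)$-bounded. For a tensor product, this is clear on elementary tensors. For an induced representation, use (6.2), Proposition 8(1), and the fact that $\varrho$ of the larger group dominates $\varrho$ of the smaller. Since $\dim W-\dim Y=l-1$, the form $I_{\mathsf S\sigma}$ converges and is continuous.

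In case (i),
$$\omega^t_{V,X}\otimes\bar\sigma=\omega^t_{W,X}\otimes\overline{\sigma\otimes\omega_X^{-e}}.$$
The two forms agree on the span of elementary tensors, which is dense for both.

In case (ii), $\mathsf S\sigma=\operatorname{Ind}_{G_X}^{G_Y}\sigma$. It has a dense subspace spanned by vectors $f\cdot v$, with $f\in C_c^\infty(G_Y)$ and $v\in\sigma$, satisfying
$$\langle y(f\cdot v),f'\cdot v'\rangle=\int_{G_X}(f'^**\delta_y*f)(x)\,\langle xv,v'\rangle\,dx,\qquad f^*(y)=\overline{f(y^{-1})}.$$
Fubini's theorem, justified by (6.1) and Proposition 8(1), gives
$$I_{\mathsf S\sigma}\big(\phi\otimes\overline{f\cdot v},\ \phi'\otimes\overline{f'\cdot v'}\big)=\int_{G_X}\big\langle\omega^t(x)\omega^t(f^*)\phi,\ \omega^t(f'^*)\phi'\big\rangle\,\overline{\langle xv,v'\rangle}\,dx .$$
Here $\omega^t=\omega^t_{W,Y}$ restricts to $\omega^t_{V,X}\otimes\omega_V^{-e}$. So the right side is the tensor product of $I_\sigma$ with the inner product of $\omega_V^{-e}$. The vectors $\omega^t(f^*)\phi$ are dense, and the lemma follows. ∎

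## 7. Proof of Theorem A

We induct on the number of blocks of $\mathbf B$ of length at least $2$.

**Reduction to $\dim V\ge\dim W$.** Suppose $\dim V=\dim W-1$, and let $\pi$ be an irreducible unitary representation of $G_W$. Use (6.2), with $t$ also far below the real parts of the infinitesimal character of $\pi$. The two new parameters have the same number of long blocks as $\mathbf B$.

A discrete chain giving $\pi$ for either new parameter ends with two singleton links at $t$. Deleting them gives a discrete chain for $\mathbf B$. Conversely, two such links can be appended to a chain for $\mathbf B$, in exactly one order. So this case follows from the case of restriction.

**All blocks are singletons.** Then $\Pi=A(\mathbf B)$ is $0$-bounded. For a dense set of vectors, the matrix coefficients of $\mathsf S\Pi$ are $O(e^{-\varrho_W(g)-(1-\varepsilon)|g|})$. This follows from $\varrho_V=\varrho_W+|g|$ for a restriction, and from (6.1) for a tensor product.

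These coefficients are square integrable. So every irreducible $\pi\subset\mathsf S\Pi$ belongs to the discrete series. The orthogonal projection onto $\pi$ shows that $m^e(\Pi,\pi)\ne0$.

Conversely, let $\pi$ be a discrete series representation with $m^e(\Pi,\pi)\ne0$.

* Suppose $\dim V>\dim W$. Beuzart-Plessis [BP, Theorem 7.2.1] proves that, for tempered $\Pi$ and $\pi$, nonzero multiplicity implies that some integral $\int_{G_W}\langle gv,v'\rangle_\Pi\overline{\langle gw,w'\rangle_\pi}\,dg$ is nonzero. Thus a square integrable coefficient of $\Pi|_{G_W}$ has a nonzero $\pi$-component, and $\pi\subset\mathsf S\Pi$.
* Suppose $V=W$. Pad $\Pi$ to $\widetilde\Pi$ as in (5.2). By the preceding case, Proposition 8 and Lemma 9, we have $\pi\subset\mathsf S\widetilde\Pi=\widehat\theta_W(\mathsf S\Pi)$. Lemma 7 gives $\pi=\theta_W(\pi)\subset\mathsf S\Pi$.

The discrete series are the $A(\mathbf B')$ with $\mathbf B'$ consisting of singletons at distinct centres. So Lemma 6 proves the theorem in this case.

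**Induction step.** Write $\mathbf B=(\mathbf B_1,B,\mathbf B_2)$, where $B$ is a longest block, of length $l\ge2$ and centre $t$. Put $\sigma=A(\mathbf B_1,\bar{\mathbf B}_2)$ and complete to a seesaw. By Theorem C, Proposition 8 and Lemma 9,
$$\mathsf S\big(A(\mathbf B)\big)\cong\widehat\theta_W(\mathsf S\sigma).$$

By induction, the irreducible subrepresentations of $\mathsf S\sigma$ are the nonzero modules $\rho=A(\mathbf D')$ coming from discrete chains on $(\mathbf B_1,\bar{\mathbf B}_2)$. Their blocks have length at most $l-1=\dim W-\dim Y$. Proposition 8 therefore identifies $\widehat\theta_W(\rho)$ with the completion of $\Theta_W(\rho)$. So each nonzero $\Theta_W(\rho)$ occurs in $\mathsf S(A(\mathbf B))$. By Lemma 7 and Howe duality, no other irreducible representation occurs.

Split such a chain at the centre $t$, with the blocks of $\mathbf B_1$ before the split and those of $\bar{\mathbf B}_2$ after it. Theorem C gives
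$$\Theta_W(\rho)=A(\mathbf D_1',B',\bar{\mathbf D}_2'),$$
where $B'$ has centre $t$ and length $l-1$. The lift is zero if no block $B'$ has the required signature.

By Lemma 5, inserting the link $(B,B')$ gives a discrete chain on $\mathbf B$. Conversely, every discrete chain on $\mathbf B$ arises in this way, as one sees by deleting the link containing $B$. ∎

## 8. Proofs of the corollaries

*Proof of Corollary D.* Sufficiency is Theorem B(1). For necessity, note that the entries of the $i$-th matched pair fill an interval $J_i$ of $\frac12\mathbb Z$ of odd cardinality. These intervals are disjoint by regularity.

If $m^+\ne0$, Theorem B(2) gives some chain presenting the two representations. Split into singleton links every link whose longer block is definite. The result is still a chain. The longer block of every remaining link is indefinite, so it is a block of $\mathbf B$ or of $\mathbf B'$. Hence each link lies in a single $J_i$.

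It follows that $\operatorname{sgn}B_i-\operatorname{sgn}B_i'$ is the sum of the signs of the links in $J_i$. Each interval contains an odd number of consecutive links, so this sum is $(-1)^{i-1}$. Thus $(\mathbf B,\mathbf B')$ is a chain.

In the $i$-th link, the shorter block has $\max(l_i,l_i')$ possible signatures. The sign then determines the longer block. This gives the count. ∎

*Proof of Corollary E.* In a discrete chain on the parameter of $\Pi(\mathbf a,\epsilon)$, the second parameter consists of a block of centre $0$ and length $p+q-2k-1$, together with $2k$ free singletons and some empty blocks.

Suppose it gives $\pi(\mathbf b,\eta)$. The infinitesimal character places the singletons at $\pm b_j$. Members of a packet are inequivalent, so the signatures are those of $\pi(\mathbf b,\eta)$.

The middle link has sign $+$, and the signs are symmetric about it. So the chain condition is exactly the stated alternation, and Theorem A applies. ∎
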